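\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sD}{\mathsf{D}}
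\newcommand{\sE}{\mathsf{E}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Ooo}{\mathcal{O}^{\circ\circ}}
\newcommand{\FF}{\mathrm{FF}}
\newcommand{\BC}{\mathrm{BC}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\Pfd}{\mathrm{Pfd}}
\newcommand{\FIsoc}{F\text{-}\mathrm{Isoc}^{\dagger}}
\newcommand{\isomap}{\xrightarrow{\ \simeq\ }}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Isoc}{Isoc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Eq}{Eq}
\DeclareMathOperator{\RH}{RH}
\DeclareMathOperator{\Loc}{Loc}

\begin{document}

\title[Riemann--Hilbert for overconvergent $F$-isocrystals]{A Riemann--Hilbert correspondence for overconvergent $F$-isocrystals of arbitrary slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

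\begin{abstract}
We prove that overconvergent $F$-isocrystals on any variety over a perfect field of characteristic $p$ are equivalent to a category of complexes of $\bQ_p$-sheaves, namely families of Banach--Colmez spaces with bounded ramification. In slope zero these are local systems, as in the theorems of Katz, Crew and Tsuzuki. As an application, we express every slope of the rigid cohomology of an open or singular variety as the cohomology of an explicit $\bQ_p$-sheaf.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Beyond slope zero}

Let $X$ be a variety over a perfect field $k$ of characteristic $p$. For smooth $X$, Katz~\cite{Katz} and Crew~\cite{Crew} showed that solving the equation $\varphi(m)=m$ identifies unit-root convergent $F$-isocrystals on $X$ with $\bQ_p$-local systems. Tsuzuki~\cite{Tsu98,Tsu02} proved that the overconvergent ones correspond to the local systems with finite monodromy at infinity. These results are the prototype of a Riemann--Hilbert correspondence in characteristic $p$. Emerton--Kisin~\cite{EK} and Bhatt--Lurie~\cite{BL} extended the torsion version to constructible sheaves.

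All of these theorems concern slope zero, whereas the $F$-isocrystals which occur in geometry usually have several slopes. It is therefore natural to ask for a description of \emph{all} overconvergent $F$-isocrystals by $p$-adic sheaves. The \'etale site is too small for this purpose, even when $X$ is a point. For convergent objects with slopes in $[0,1]$, Dieudonn\'e theory~\cite{dJ} provides sheaves on the flat site, and Fontaine--Jannsen~\cite{FJ} proposed a programme for higher slopes. When $X=\Spec k$, an answer follows from the work of Colmez~\cite{Col}, Le Bras~\cite{LB}, Ansch\"utz~\cite{Ans} and Ansch\"utz--Le Bras~\cite{ALB}: an isocrystal is the same as a Banach--Colmez space defined over $k$, where slopes of one sign are placed in cohomological degree one.

\subsection{Main result}

We answer the question for all varieties, with no assumption on the slopes, on the singularities, or on the existence of a lift.

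Let $\Xb$ be a separated $k$-scheme of finite type, let $D\subset\Xb$ be a locally principal closed subscheme, and put $X=\Xb\setminus D$. We write $\FIsoc(X,\Xb)$ for Berthelot's category of $F$-isocrystals on $X$ which are overconvergent along $D$. For $D=\emptyset$ these are the convergent $F$-isocrystals. For $\Xb$ proper they are the overconvergent $F$-isocrystals on $X$. Every separated $X$ of finite type has such a compactification, by Nagata's theorem and a blow-up.

Let $\Pfd_k$ be the category of perfectoid spaces over $k$ with the v-topology, and let $\Ooo\subset\cO^+$ be the sheaf of topologically nilpotent functions.

\begin{defn}\label{def:XN}
For $N\geq1$, let $X_N^\dagger$ be the presheaf on $\Pfd_k$ whose $S$-points are the following pairs $(\cI,x)$. The first entry is an ideal $\cI\subset\cO_S^+$ which is locally generated by a unit of $\cO_S$. The second is a $k$-morphism of locally ringed spaces
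\[
  x\colon\bigl(S,\cO_S^+/\cI^N\Ooo_S\bigr)\to\Xb
\]
such that the ideal of $D$ generates $\cI/\cI^N\Ooo_S$. We write $X^\dagger$ for the tower $\cdots\to X_2^\dagger\to X_1^\dagger$.
\end{defn}

If $D=\emptyset$, then $X_N^\dagger$ is the sheaf $X(\cO^+/\Ooo)$ for every $N$. If $(\Xb,D)=(\bP^1,\infty)$ and $C$ is a perfectoid field, then $X_N^\dagger(C,\cO_C)$ is the quotient of $C$ in which $x$ and $y$ are identified when
\[
  |x|\leq1\text{ and }|x-y|<1,
  \qquad\text{or}\qquad
  |x|>1\text{ and }|x^{-1}-y^{-1}|<|x|^{-N}.
\]
Thus $N$ bounds the ramification along $D$, in the manner of Abbes--Saito~\cite{AS}.

A \emph{Banach--Colmez complex} on $X_N^\dagger$ is a complex of v-sheaves of $\bQ_p$-modules which can locally be built from the two sheaves
\[
  \bQ_p\qquad\text{and}\qquad 1+\Ooo
\]
by finitely many shifts, cones and retracts. It is a \emph{Banach--Colmez bundle} if its geometric fibres are sums of the standard Banach--Colmez spaces $\BC(s)$, $s\in\bQ$; see Definition~\ref{def:BC}. Taking the colimit over $N$ along pullback gives categories
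\[
  \BC(X^\dagger)\subset D_{\BC}(X^\dagger,\bQ_p).
\]
Their morphisms are simply morphisms in the derived category of $\bQ_p$-sheaves. The objects carry neither a Frobenius nor a connection.

\begin{introthm}[Corollary~\ref{cor:main}]\label{introthm:main}
There is a canonical equivalence
\[
  \RH\colon\FIsoc(X,\Xb)\isomap\BC(X^\dagger).
\]
The target is the heart of a bounded $t$-structure on $D_{\BC}(X^\dagger,\bQ_p)$, and for all $M,M'\in\FIsoc(X,\Xb)$ one has
\[
  R\Hom\bigl(\RH(M),\RH(M')\bigr)\cong
  R\Gamma_{\rig}\bigl((X,\Xb),M^\vee\otimes M'\bigr)^{\varphi=1}.
\]
\end{introthm}

Here the superscript denotes the fibre of $\varphi-1$. Locally, $\RH(M)$ is the complex of solutions of $\varphi(m)=m$ in the period ring of the relative Fargues--Fontaine curve.

\begin{remark}
The complex $\RH(M)$ is a $\bQ_p$-local system if and only if $M$ is unit-root (Theorem~\ref{thm:slopes}). In that case it extends the local system of Katz and Crew (Remark~\ref{rmk:Crew}). We only treat $F$-isocrystals in this paper, and make no claim about more general arithmetic $\mathcal D$-modules.
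\end{remark}

\subsection{Application: the slopes of rigid cohomology}

\'Etesse--Le Stum~\cite{ELS} identified the slope zero part of compactly supported rigid cohomology with $p$-adic \'etale cohomology. Without supports this fails: over an algebraically closed field, $H^1_{\rig}(\bA^1)$ vanishes, while $\bA^1$ has an infinite-dimensional space of $\bQ_p$-torsors. Passing to $X^\dagger$ removes the discrepancy, in every slope. Let $\bB$ be the period sheaf recalled in \S\ref{subsec:FF}, and write $H^i(X^\dagger,-):=\varinjlim_NH^i(X_N^\dagger,-)$.

\begin{introthm}[Corollary~\ref{cor:cohomology}]\label{introthm:cohomology}
Suppose that $k$ is algebraically closed and that $\Xb$ is proper. For all integers $i,a\geq0$ and $b\geq1$,
\[
  H^i_{\rig}(X)^{\varphi^b=p^a}\cong H^i\bigl(X^\dagger,\bB^{\varphi^b=p^a}\bigr).
\]
In particular, $H^i_{\rig}(X)^{\varphi=1}\cong H^i(X^\dagger,\bQ_p)$ and $H^i_{\rig}(X)^{\varphi=p}\cong H^i(X^\dagger,1+\Ooo)$.
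\end{introthm}

\subsection{Proof of Theorem~\ref{introthm:main}}

By the full faithfulness theorem of Ansch\"utz--Le Bras~\cite{ALB}, Banach--Colmez complexes on $X_N^\dagger$ are the same as perfect complexes on its Fargues--Fontaine curve. We compute that curve.

Locally, embed $\Xb$ into $\bA^n$ with equations $g_j$, and let $f$ define $D$. An open subspace of a perfectoid polydisc then covers $X_N^\dagger$. Its \v Cech nerve is cut out by inequalities of the form
\begin{equation}\label{eq:intro}
  |g_j(x_0)|<|f(x_0)|^N,\qquad |x_i-x_0|<|f(x_0)|^N.
\end{equation}
Teichm\"uller lifts are additive modulo $p$. Hence, on the part of the curve where $|f|^N>|p|$, the same inequalities may be read in characteristic zero. There they define strict neighbourhoods of the tubes of $X$, with all $p$-power roots of the coordinates adjoined. Flat descent removes the roots, and what remains of the descent datum is a Taylor isomorphism.

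The neighbourhoods~\eqref{eq:intro} are in general not cofinal among strict neighbourhoods. Dwork's method of continuation by Frobenius shows that every overconvergent $F$-isocrystal nevertheless lives on one of them. The same method lets us ignore the part of the curve where $|f|$ is small.

\subsection{Comparison with other descriptions of isocrystals}

Gleason--Ivanov--Zillinger~\cite{GIZ} extend Ansch\"utz's theorem to perfect schemes. The isocrystals in their theorem are Frobenius modules over the Witt vectors of the perfection, so they have no connection and no condition at the boundary. The sheaf $X(\cO^+/\Ooo)$ is familiar from the theory of specialisation for v-sheaves~\cite{Gle}.

The idea of recovering convergent isocrystals from the perfection by flat descent is due to Drinfeld~\cite{Dri18}. For $X=\Spec k$, our argument reduces to descent along the structure map of the curve, as in~\cite{ALM}. Ansch\"utz--Bosco--Le Bras--Rodr\'iguez Camargo--Scholze~\cite{ABLRS} relate $p$-adic differential equations to Fargues--Fontaine curves by forming analytic de Rham stacks, whose test objects have nilpotents. Here all test objects are perfectoid of characteristic $p$, and this is what allows the passage to $\bQ_p$-sheaves.

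Finally, over a finite field the theory of companions~\cite{Abe} relates overconvergent $F$-isocrystals to $\ell$-adic sheaves. It concerns isomorphism classes of semisimple objects and does not give a functor.

\subsection{Ground fields and rings}

Throughout, $k$ is a perfect field of characteristic $p>0$. We put $W=W(k)$ and $K=W[1/p]$, with Frobenius $\sigma$. Frobenius structures refer to the $p$-th power map, and rigid cohomology has coefficients in $K$.

\subsection{Conventions}

Derived categories are stable $\infty$-categories, and their limits and colimits are formed in that sense. We bound the size of perfectoid spaces by a cardinal as in~\cite[\S4]{ECD}. We write $\bQ_p$ for the sheaf $S\mapsto C^0(|S|,\bQ_p)$. The radii $\eta,\lambda,\mu$ are rational powers of $|p|$, and $\epsilon$ is a positive rational number. On an adic space, an inequality with rational exponents is read after raising both sides to a suitable power.

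\section{Background}

\subsection{Perfect complexes and Frobenius}

For an adic space $U$, let $\Perf(U)$ be the category of perfect complexes of $\cO_U$-modules. It satisfies descent for open covers. All adic spaces over $K$ in this paper are sousperfectoid, and $\Perf(\Spa(A,A^+))=\Perf(A)$ by~\cite{And}. For a simplicial adic space, we put $\Perf(U^\bullet):=\varprojlim_{[m]\in\Delta}\Perf(U^m)$.

\begin{thm}[{Drinfeld, Mathew~\cite{Mat}; see also \cite[Theorem~2.2]{BS}}]\label{thm:DM}
Let $A_0\to B_0$ be a map of $p$-adically complete and $p$-torsion-free rings which is faithfully flat modulo $p$. Let $B_0^\bullet$ be its $p$-completed \v Cech nerve. Then
\[
  \Perf(A_0[1/p])\isomap\varprojlim_{\Delta}\Perf(B_0^\bullet[1/p]).
\]
\end{thm}

Let $\Phi$ be an endomorphism of an adic space and let $U$ be an open subspace. We define
\[
  \Perf^\Phi(U):=\Eq\bigl(\Perf(U)\rightrightarrows\Perf(U\cap\Phi^{-1}U)\bigr),
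\]
where the two functors are restriction and $\Phi^*$. An object is a perfect complex $E$ on $U$ with an isomorphism $\Phi^*E\cong E$ over $U\cap\Phi^{-1}U$. We use the same notation for simplicial spaces. The next lemma is the form of Dwork's continuation argument which we need.

\begin{lem}\label{lem:Dwork}
Let $V$ be open, and put $V_j:=\Phi^{-j}V$ and $V_\infty:=\bigcup_{j\geq0}V_j$. Suppose that $V_0\cap V_j\subset V_1$ for all $j\geq1$. Then restriction is an equivalence
\[
  \Perf^\Phi(V_\infty)\isomap\Perf^\Phi(V).
\]
\end{lem}

\begin{proof}
Put $A_j:=V_0\cup\dots\cup V_j$. We have $\Perf^\Phi(V_\infty)=\varprojlim_j\Perf^\Phi(A_j)$, so it suffices to treat the restriction from $A_{j+1}=A_j\cup\Phi^{-1}A_j$ to $A_j$. The hypothesis gives
\[
  A_{j+1}\cap\Phi^{-1}A_{j+1}=\Phi^{-1}A_j\cup(V_0\cap V_{j+2})=\Phi^{-1}A_j.
\]
Thus an object of $\Perf^\Phi(A_{j+1})$ consists of complexes $E$ on $A_j$ and $E'$ on $\Phi^{-1}A_j$, an isomorphism $E'\cong E$ on the intersection, and an isomorphism $\alpha\colon\Phi^*E\cong E'$ on $\Phi^{-1}A_j$. Given $E$, the space of pairs $(E',\alpha)$ is contractible. The remaining data form an object of $\Perf^\Phi(A_j)$.
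\end{proof}

\subsection{The Fargues--Fontaine curve}\label{subsec:FF}

We follow~\cite[Chapter~II]{FS}. For $S=\Spa(R,R^+)\in\Pfd_k$ with pseudo-uniformiser $\varpi$, put
\[
  Y_S:=\Spa W(R^+)\setminus V(p[\varpi]),\qquad \FF_S:=Y_S/\varphi^{\bZ}.
\]
These constructions glue to all $S\in\Pfd_k$. The space $Y_S$ lives over $K$, and $\varphi$ is $\sigma$-semilinear. If $L/K$ is a perfectoid field, then $Y_S\times_KL$ is perfectoid with tilt $S\times_k\Spa L^\flat$. If $S'\subset S$ is the locus $|u|\leq|v|\neq0$, then $Y_{S'}\subset Y_S$ is the locus $|[u]|\leq|[v]|\neq0$. We write $\bB$ for the sheaf $S\mapsto\cO(Y_S)$.

For $s\in\bQ$, let $\cO(s)$ be the standard vector bundle of slope $s$. It comes from an isocrystal of slope $-s$. A \emph{geometric point} is a space $\Spa(C,\cO_C)$ with $C$ algebraically closed. Over a geometric point, every vector bundle is a direct sum of bundles $\cO(s)$. This defines the slopes of a vector bundle on $\FF_S$ at a point of $S$. They depend only on the rank one generisation of that point.

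For $\cE\in\Perf(\FF_S)$, let $R\tau_*\cE\in D(S_v,\bQ_p)$ be the complex of sheaves $S'\mapsto R\Gamma(\FF_{S'},\cE)$. By~\cite[\S II.2.1]{FS},
\begin{equation}\label{eq:generators}
  R\tau_*\cO=\bQ_p,\qquad R\tau_*\cO(1)=\bB^{\varphi=p}\cong1+\Ooo.
\end{equation}

\begin{thm}[{Kedlaya--Liu~\cite{KL}; see \cite[\S\S II.2--II.3]{FS}}]\label{thm:KL}
Let $\cE$ be a vector bundle on $\FF_S$.
\begin{itemize}
\item[(i)] If $S$ is affinoid, then $\cE$ is a quotient of a finite sum of line bundles $\cO(n)$, and $H^i(\FF_S,\cE)=0$ for $i\geq2$.
\item[(ii)] The set of points of $S$ at which all slopes of $\cE$ lie in a given closed interval is open.
\item[(iii)] If all slopes at all points are $\geq0$, then $R\tau_*\cE$ lies in degree $0$. If they are $<0$, it lies in degree $1$. If they are $0$, it is a $\bQ_p$-local system.
\end{itemize}
\end{thm}

\begin{thm}[{Ansch\"utz--Le Bras~\cite[\S\S2--3]{ALB}}]\label{thm:ALB}
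\leavevmode
\begin{itemize}
\item[(i)] The functor $S\mapsto\Perf(\FF_S)$ satisfies v-descent.
\item[(ii)] If $S$ is affinoid, every object of $\Perf(\FF_S)$ is represented by a bounded complex of vector bundles.
\item[(iii)] The functor $R\tau_*\colon\Perf(\FF_S)\to D(S_v,\bQ_p)$ is fully faithful.
\end{itemize}
\end{thm}

\subsection{Banach--Colmez complexes}

Let $Z$ be a presheaf on $\Pfd_k$, and let $Z_v$ be the site of perfectoid spaces over $Z$. Put $\Perf(\FF_Z):=\varprojlim_{S\to Z}\Perf(\FF_S)$ and $\BC(s):=R\tau_*\cO(s)$.

\begin{defn}\label{def:BC}
Let $D_{\BC}(Z,\bQ_p)\subset D(Z_v,\bQ_p)$ be the full subcategory of complexes which v-locally lie in the thick subcategory generated by $\bQ_p$ and $1+\Ooo$. Let $\BC(Z)\subset D_{\BC}(Z,\bQ_p)$ consist of the objects whose pullback to every geometric point is a finite direct sum of complexes $\BC(s)$.
\end{defn}

The following consequence of Theorem~\ref{thm:ALB} is essentially contained in~\cite{ALB}.

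\begin{prop}\label{prop:BC}
The functor $R\tau_*$ is an equivalence $\Perf(\FF_Z)\isomap D_{\BC}(Z,\bQ_p)$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:ALB}, $R\tau_*$ is fully faithful and membership in its essential image is a v-local condition. The image is thick, and it contains $\bQ_p$ and $1+\Ooo$ by~\eqref{eq:generators}. It remains to show that $\cO$ and $\cO(1)$ generate $\Perf(\FF_S)$ as a thick subcategory when $S$ is affinoid over a geometric point.

Over a geometric point, two $\bQ_p$-linearly independent sections of $\cO(1)$ have no common zero. They give exact sequences
\[
  0\to\cO(n-1)\to\cO(n)^{\oplus2}\to\cO(n+1)\to0,
\]
so all $\cO(n)$ are generated. For a vector bundle $\cE$, Theorem~\ref{thm:KL}(i) gives an exact sequence of vector bundles $0\to\cE'\to\cF_1\to\cF_0\to\cE\to0$ in which $\cF_0$ and $\cF_1$ are sums of bundles $\cO(n)$. It also gives $\Ext^2(\cE,\cE')=0$. Hence $\cE$ is a retract of $[\cF_1\to\cF_0]$. We conclude by Theorem~\ref{thm:ALB}(ii).
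\end{proof}

\subsection{Overconvergent isocrystals}\label{subsec:isoc}

A \emph{chart} for $(\Xb,D)$ is a presentation
\[
  \Xb=\Spec k[T]/(g_1,\dots,g_r),\qquad D=V(f),\qquad T=(T_1,\dots,T_n),
\]
together with lifts of $f$ and the $g_j$ to $W[T]$, denoted by the same letters. Suppose that a chart is given. Put $\sP:=\Spa K\langle T\rangle$. Let $\Phi$ be the $\sigma$-semilinear endomorphism of $\sP^{m+1}$ which raises all coordinates to the $p$-th power. For a polynomial $h$ over $W$, we have
\begin{equation}\label{eq:estimates}
  |h(x)-h(y)|\leq|x-y|,\qquad|\Phi^*h-h^p|\leq|p|.
\end{equation}

Write the points of $\sP^{m+1}$ as $(x_0,\dots,x_m)$. Let $H_m$ be the finite set of polynomials consisting of the $g_j(x_0)$ and the coordinates of the $x_i-x_0$. We abbreviate
\[
  \delta:=\max_{h\in H_m}|h|,\qquad|f|:=|f(x_0)|.
\]
For $|p|<\eta<\lambda<1$, consider the smooth affinoids
\[
  V^m(\eta,\lambda):=\{\delta\leq\eta,\ |f|\geq\lambda\}\subset\sP^{m+1}.
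\]
By~\eqref{eq:estimates}, they form a simplicial subspace of $\sP^{\bullet+1}$, and
\begin{equation}\label{eq:PhiV}
  \Phi^{-1}V^m(\eta,\lambda)=V^m(\eta^{1/p},\lambda^{1/p}).
\end{equation}

From now on, $\eta:=|p|^{1/2}$ and $\eta_j:=\eta^{1/p^j}$. The tube $]\Xb[_m$ of the diagonally embedded $\Xb$ in $\sP^{m+1}$ is the union of the affinoids $\{\delta\leq\eta_j\}$. On the $j$-th of these, the $V^m(\eta_j,\lambda)$ with $\lambda\to1$ are cofinal among the traces of strict neighbourhoods of the tube of $X$. An overconvergent isocrystal is a coherent module over the overconvergent structure sheaf of $]\Xb[_0$, with a Taylor isomorphism on $]\Xb[_1$ which satisfies the cocycle condition on $]\Xb[_2$; see~\cite[\S2]{Ber96} and~\cite[Chapters~5 and~7]{LS}. In our notation this reads
\begin{equation}\label{eq:Isoc}
  \Isoc^\dagger(X,\Xb)=\varprojlim_j\cH_j,\qquad
  \cH_j:=\varinjlim_{\lambda\to1}\Coh\bigl(V^\bullet(\eta_j,\lambda)\bigr),
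\end{equation}
where $\Coh$ denotes cartesian coherent sheaves. Frobenius pullback is induced by $\Phi$. For $M\in\Isoc^\dagger(X,\Xb)$, define the cosimplicial vector space
\[
  C_j^\bullet(M):=\varinjlim_{\lambda\to1}\Gamma\bigl(V^\bullet(\eta_j,\lambda),M\bigr).
\]

\begin{lem}\label{lem:CA}
There is a natural isomorphism $R\Gamma_{\rig}((X,\Xb),M)\cong R\varprojlim_jC_j^\bullet(M)$, compatible with Frobenius pullback.
\end{lem}

\begin{proof}
We use the argument of Bhatt--de Jong~\cite[\S2]{BdJ}. Let $L^m=\bigoplus_{i=0}^mK^n$ be the span of the differentials of the coordinates on $\sP^{m+1}$. Consider the double complexes
\[
  C_j^m(M)\otimes_K\textstyle\bigwedge^qL^m\qquad(m,q\geq0),
\]
with the cosimplicial and de Rham differentials, and apply $R\varprojlim_j$.

For fixed $m$ we obtain the overconvergent de Rham cohomology of $M$ on $]\Xb[_m$, because the $V^m(\eta_j,\lambda)$ are affinoid. Rigid cohomology is independent of the embedding~\cite[\S6.5]{LS}, so every coface map is a quasi-isomorphism. The total complex therefore computes $R\Gamma_{\rig}((X,\Xb),M)$.

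On the other hand, the identity of $L^\bullet$ is cosimplicially homotopic to zero. Such homotopies are preserved by termwise exterior powers and by termwise tensor product with $C_j^\bullet(M)$. Hence the cosimplicial complexes with $q>0$ are acyclic, and only $q=0$ contributes.
\end{proof}

For a general pair $(\Xb,D)$, both isocrystals and rigid cohomology are obtained by Zariski descent on $\Xb$.

\section{Key descent computations}\label{sec:key}

Throughout this section we fix a chart and keep the notation of \S\ref{subsec:isoc}. Our goal is Theorem~\ref{thm:local}.

\subsection{A perfectoid presentation}

Let $B$ be the perfectoid closed unit polydisc with coordinates $T$ over $k(\!(t^{1/p^\infty})\!)$. An $S$-point of $B$ over $k$ is a pair $(x,t)$, where $x\in\cO^+(S)^n$ and $t$ is a topologically nilpotent unit. The products $B^{m+1}$ over $k$ are perfectoid spaces, with coordinates $(x_i,t_i)_{0\leq i\leq m}$. Define the open subspace
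\[
  Q_N^m:=\bigcup_{\epsilon>0}\bigl\{|h|\leq|t_0|^\epsilon|f|^N\neq0\text{ for all }h\in H_m\bigr\}\subset B^{m+1}.
\]
Here the polynomials are reduced modulo $p$, and the condition $|f|\neq0$ is imposed even if $H_m$ is empty. An $S$-point of $B^{m+1}$ lies in $Q_N^m$ exactly when $f(x_0)$ is a unit of $\cO_S$ and every $h\in H_m$ is a section of $f(x_0)^N\Ooo_S$. In particular, there is a map
\[
  Q_N^0\to X_N^\dagger,\qquad(x,t)\mapsto\bigl(f(x)\cO^+,\ x\bmod f(x)^N\Ooo\bigr).
\]

\begin{lem}\label{lem:cover}
This map is locally surjective, and its \v Cech nerve is $Q_N^\bullet$. Consequently,
\[
  \Perf(\FF_{X_N^\dagger})\isomap\Perf^\varphi(Y_{Q_N^\bullet}).
\]
\end{lem}

\begin{proof}
Let $(\cI,\overline x)\in X_N^\dagger(S)$. Locally on $S$, choose a pseudo-uniformiser $t$ and lift the coordinates of $\overline x$ to $x\in\cO^+(S)^n$. Then $g_j(x)\in\cI^N\Ooo$, and $f(x)$ generates $\cI$ modulo $\cI\Ooo$. The stalks of $\Ooo$ lie in the maximal ideals of the stalks of $\cO^+$, so $f(x)$ generates $\cI$. Thus $(x,t)$ is a point of $Q_N^0$ above $(\cI,\overline x)$.

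Let $(x_0,t_0)\in Q_N^0(S)$ and $(x_1,t_1)\in B(S)$. If $(x_1,t_1)$ lies in $Q_N^0$ and has the same image as $(x_0,t_0)$, then $x_1\equiv x_0$ modulo $f(x_0)^N\Ooo$. Conversely, this congruence gives $f(x_1)\in f(x_0)(1+\Ooo)$, since $N\geq1$, and it gives $g_j(x_1)\in f(x_0)^N\Ooo$. So $(x_1,t_1)$ lies in $Q_N^0$ and has the same image. This identifies the \v Cech nerve. The last assertion follows from Theorem~\ref{thm:ALB}(i).
\end{proof}

\subsection{Computing the curve}

Let $\sA$ be the space $Y_S$ for $S=\Spa k(\!(t^{1/p^\infty})\!)$. It is the increasing union of the affinoids $\sA_c:=\{|p|^c\leq|[t]|\leq|p|^{1/c}\}$, $c\geq1$. Put
\[
  \sE:=\Spa K\langle T^{1/p^\infty}\rangle\times_K\sA,\qquad
  \sE_c:=\Spa K\langle T^{1/p^\infty}\rangle\times_K\sA_c.
\]
We write $\pi$ for the projection $\sE\to\sP$ and for its powers.

\begin{lem}\label{lem:YB}
The Teichm\"uller lifts of the coordinates define an isomorphism of simplicial adic spaces $Y_{B^{\bullet+1}}\cong\sE^{\bullet+1}$. Under it, $\pi\circ\varphi=\Phi\circ\pi$.
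\end{lem}

\begin{proof}
Teichm\"uller lifts have compatible $p$-power roots, so they define a simplicial map $Y_{B^{\bullet+1}}\to\sE^{\bullet+1}$. The formula $\varphi([u])=[u]^p$ gives the compatibility with Frobenius. Let $L$ be the completion of $K(p^{1/p^\infty})$. After base change to $L$, both spaces in degree $m$ are perfectoid with tilt $B^{m+1}\times_k\Spa L^\flat$, and our map tilts to the identity.

The preimage of $\sE_c^{m+1}$ is affinoid. Indeed, it is a rational subset of the part $|p|^c\leq|[t_0]|\leq|p|^{1/c}$ of $Y_{B'}$, where $B'\subset B^{m+1}$ is the affinoid on which $|t_0|^{c^2}\leq|t_i|\leq|t_0|^{1/c^2}$ for all $i$. Since $K$ is a direct summand of the Banach space $L$, a map of Banach $K$-algebras which becomes an isomorphism over $L$ is an isomorphism. The map is also surjective on points, because it is so over $L$.
\end{proof}

Call a pair $(N,\mu)$ \emph{admissible} if $N\geq1$, $\mu<1$ and $\mu^N>|p|$. For such a pair, define
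\[
  U_\epsilon^m:=\bigl\{|f|\geq\mu,\ \delta\leq|p|^\epsilon|f|^N\bigr\},\qquad
  U^m(N,\mu):=\bigcup_{\epsilon>0}U_\epsilon^m\subset\sP^{m+1}.
\]
Suppose that $x_0\in U_\epsilon^0$ and $|x_1-x_0|\leq|p|^\epsilon|f(x_0)|^N$. By~\eqref{eq:estimates}, $|f(x_1)|=|f(x_0)|$ and $x_1\in U_\epsilon^0$. Hence $U_\epsilon^\bullet$ is the nerve of an equivalence relation on $U_\epsilon^0$. Moreover, if $\sD$ is the closed polydisc of radius $|p|^\epsilon$ with coordinates $z=(z_1,\dots,z_n)$, then
\begin{equation}\label{eq:fibration}
  U_\epsilon^m\times_K\sD\cong U_\epsilon^{m+1},\qquad x_{m+1}=x_0+f(x_0)^Nz.
\end{equation}
Admissibility gives $|p|\leq|p|^\epsilon\mu^N$ for small $\epsilon$. Therefore~\eqref{eq:estimates} also shows that
\begin{equation}\label{eq:PhiU}
  \Phi^{-1}U^m(N,\mu)=U^m(N,\mu^{1/p})\subset U^m(N,\mu).
\end{equation}

\begin{prop}\label{prop:curve}
Let $(N,\mu)$ be admissible. Under Lemma~\ref{lem:YB}, the locus $|[f]|\geq\mu$ in $Y_{Q_N^m}$ is $\pi^{-1}U^m(N,\mu)$. Restriction is an equivalence
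\[
  \Perf^\varphi(Y_{Q_N^\bullet})\isomap\Perf^\varphi\bigl(\pi^{-1}U^\bullet(N,\mu)\bigr).
\]
\end{prop}

\begin{proof}
For a polynomial $h$ over $W$, write $[h]$ for the Teichm\"uller lift of its reduction. At every point of $Y_{B^{m+1}}$, both $p$ and $[t_0]$ are topologically nilpotent units. So $Y_{Q_N^m}$ is the locus where $|[f]|\neq0$ and, for some $\epsilon>0$,
\[
  |[h]|\leq|p|^\epsilon|[f]|^N\qquad\text{for all }h\in H_m.
\]
The Witt vectors $[h]$ and $\pi^*h=h([x_0],\dots,[x_m])$ agree modulo $p$. Thus
\[
  |[h]-\pi^*h|\leq|p|,
\]
and likewise for $f$. Since $\mu>|p|$, we have $|[f]|\geq\mu$ if and only if $|\pi^*f|\geq\mu$, and then $|[f]|=|\pi^*f|$. On this locus $|p|\leq|p|^\epsilon|[f]|^N$ for small $\epsilon$. We may therefore replace $[h]$ by $\pi^*h$ in the inequalities, which proves the first assertion.

Let $V\subset Y_{Q_N^m}$ be this locus. Then $\varphi^j(V)$ is the locus $|[f]|\geq\mu^{p^j}$. These opens increase with $j$ and cover $Y_{Q_N^m}$. Pullback by $\varphi$ identifies $\Perf^{\varphi^{-1}}$ with $\Perf^\varphi$ on every open. The second assertion follows by applying Lemma~\ref{lem:Dwork} to $\varphi^{-1}$ and taking the limit over $[m]\in\Delta$.
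\end{proof}

\subsection{Removing the roots}

\begin{prop}\label{prop:roots}
For admissible $(N,\mu)$, pullback is an equivalence
\[
  \pi^*\colon\Perf\bigl(U^\bullet(N,\mu)\bigr)\isomap\Perf\bigl(\pi^{-1}U^\bullet(N,\mu)\bigr).
\]
It induces an equivalence $\Perf^\Phi(U^\bullet(N,\mu))\simeq\Perf^\varphi(\pi^{-1}U^\bullet(N,\mu))$.
\end{prop}

\begin{proof}
By~\eqref{eq:PhiU}, the second assertion follows from the first for $\mu$ and $\mu^{1/p}$. The functor $\Perf$ turns increasing unions of opens into limits. So we may fix $\epsilon$ and $c$, and prove the first assertion for $\widetilde U^\bullet\to U_\epsilon^\bullet$, where $\widetilde U^m$ is the preimage of $U_\epsilon^m$ in $\sE_c^{m+1}$.

For $a,b\geq0$, let $Z^{a,b}$ be the preimage of $U_\epsilon^{a+b+1}$ in $\sP^{a+1}\times\sE_c^{b+1}$. These affinoids form a bisimplicial space with projections
\[
  q_1\colon Z^{a,b}\to U_\epsilon^a,\qquad q_2\colon Z^{a,b}\to\widetilde U^b.
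\]
We write their points as $(x_0,\dots,x_a;y_0,\dots,y_b)$.

Fix $b$. The augmented simplicial space $Z^{\bullet,b}\to\widetilde U^b$ has an extra degeneracy, which inserts $\pi(y_0)$ among the $x_i$. Hence
\begin{equation}\label{eq:rows}
  q_2^*\colon\Perf(\widetilde U^b)\isomap\Perf(Z^{\bullet,b}).
\end{equation}

Fix $a$. Since $U_\epsilon^\bullet$ is the nerve of an equivalence relation, $Z^{a,\bullet}$ is the \v Cech nerve of $Z^{a,0}\to U_\epsilon^a$. Put $A_0:=\cO^+(U_\epsilon^a)$. By~\eqref{eq:fibration}, $\cO(Z^{a,0})=B_0[1/p]$, where
\[
  B_0:=\bigl(A_0\widehat\otimes_W\cO^+(\sD)\bigr)
  \widehat\otimes_{W\langle T\rangle}W\langle T^{1/p^\infty}\rangle
  \widehat\otimes_W\cO^+(\sA_c)
\]
and $T$ maps to $x_0+f(x_0)^Nz$. The rings $\cO^+(\sD)$ and $\cO^+(\sA_c)$ are non-zero, $p$-adically complete and $p$-torsion-free. They are thus completions of non-zero free $W$-modules. Similarly, $W\langle T^{1/p^\infty}\rangle$ is the completion of a non-zero free $W\langle T\rangle$-module. It follows that $B_0$ is the completion of a free $A_0$-module on a non-empty basis. Theorem~\ref{thm:DM} gives
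\begin{equation}\label{eq:columns}
  q_1^*\colon\Perf(U_\epsilon^a)\isomap\Perf(Z^{a,\bullet}).
\end{equation}

A limit over $\Delta\times\Delta$ may be computed on the diagonal. By~\eqref{eq:rows} and~\eqref{eq:columns}, both $q_1^*$ and $q_2^*$ are therefore equivalences onto $\varprojlim_{[m]}\Perf(Z^{m,m})$. Consider the simplicial map
\[
  d\colon\widetilde U^m\to Z^{m,m},\qquad y\mapsto(\pi(y);y).
\]
Since $q_2d=\mathrm{id}$, the functor $d^*$ is an equivalence. Since $q_1d=\pi$, so is $\pi^*$.
\end{proof}

\subsection{From bounded ramification to overconvergence}

Put
\[
  \Perf(\FF_{X^\dagger}):=\varinjlim_N\Perf(\FF_{X_N^\dagger}),\qquad
  \cP:=\varinjlim_{\lambda\to1}\Perf^\Phi\bigl(V^\bullet(\eta,\lambda)\bigr),
\]
and let $V_\infty^m(\lambda):=\bigcup_{j\geq0}\Phi^{-j}V^m(\eta,\lambda)$.

\begin{lem}\label{lem:cofinal}
Let $(N,\mu)$ be admissible and let $\eta<\lambda<1$.
\begin{itemize}
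\item[(i)] If $\lambda\geq\mu$ and $\lambda^N>\eta$, then $V_\infty^\bullet(\lambda)\subset U^\bullet(N,\mu)$.
\item[(ii)] If $\mu\geq\lambda$ and $\lambda^N\leq\eta^p$, then $U^\bullet(N,\mu)\subset V_\infty^\bullet(\lambda)$.
\end{itemize}
In particular, the families $V_\infty^\bullet(\lambda)$ and $U^\bullet(N,\mu)$ are mutually cofinal.
\end{lem}

\begin{proof}
In (i), choose $\epsilon$ with $\eta\leq|p|^\epsilon\lambda^N$. Then $V^m(\eta,\lambda)\subset U_\epsilon^m$, and we conclude by~\eqref{eq:PhiU}.

In (ii), take a point of $U^m(N,\mu)$. There $\delta\leq|p|^\epsilon$ for some $\epsilon$, so there is a least $j\geq0$ with $\delta\leq\eta_j$. By~\eqref{eq:PhiV}, it suffices to show that $|f|\geq\lambda^{1/p^j}$. For $j=0$, this holds because $\mu\geq\lambda$. For $j>0$, minimality gives
\[
  |f|^N\geq\delta>\eta_{j-1}=(\eta^p)^{1/p^j}\geq\bigl(\lambda^{1/p^j}\bigr)^N.
\]

Given $(N,\mu)$, the hypothesis of (i) holds for $\lambda$ close to $1$. Given $\lambda$, we arrange the hypothesis of (ii) by choosing first $N$ large and then $\mu$ close to $1$.
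\end{proof}

\begin{thm}\label{thm:local}
The preceding functors induce an equivalence $\cP\simeq\Perf(\FF_{X^\dagger})$. It sends an object represented by a vector bundle to an object represented by a vector bundle.
\end{thm}

\begin{proof}
Lemma~\ref{lem:cover} and Propositions~\ref{prop:curve} and~\ref{prop:roots} give
\[
  \Perf(\FF_{X_N^\dagger})\simeq\Perf^\Phi\bigl(U^\bullet(N,\mu)\bigr)
\]
for every admissible pair. All functors involved are pullbacks, so these equivalences are compatible with increasing $N$ and $\mu$. The admissible pairs form a directed set in which every $N$ occurs. By Lemma~\ref{lem:cofinal},
\[
  \Perf(\FF_{X^\dagger})\simeq\varinjlim_{(N,\mu)}\Perf^\Phi\bigl(U^\bullet(N,\mu)\bigr)
  \simeq\varinjlim_\lambda\Perf^\Phi\bigl(V_\infty^\bullet(\lambda)\bigr).
\]
For $j\geq1$, equation~\eqref{eq:PhiV} gives
\[
  V^m(\eta,\lambda)\cap\Phi^{-j}V^m(\eta,\lambda)=V^m(\eta,\lambda^{1/p^j})\subset\Phi^{-1}V^m(\eta,\lambda).
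\]
Lemma~\ref{lem:Dwork} therefore identifies the last colimit with $\cP$.

The functor from $\cP$ is a composite of pullbacks, of v-descent, and of the extensions in Lemma~\ref{lem:Dwork}. Such an extension is locally an iterated Frobenius pullback of the given complex. Each step preserves vector bundles.
\end{proof}

\section{The Riemann--Hilbert correspondence}

\subsection{Isocrystals on a single closed tube}

We keep the chart for one more statement.

\begin{prop}\label{prop:heart}
The category $\cP$ has a bounded $t$-structure with heart $\FIsoc(X,\Xb)$. The objects of the heart are represented by vector bundles, and
\[
  R\Hom_{\cP}(M,M')\cong R\Gamma_{\rig}\bigl((X,\Xb),M^\vee\otimes M'\bigr)^{\varphi=1}.
\]
\end{prop}

\begin{proof}
Each $V^m(\eta,\lambda)$ is a smooth affinoid, so its perfect complexes are the bounded complexes with coherent cohomology. The face maps and $\Phi$ are flat. The standard $t$-structures therefore induce a bounded $t$-structure on $\cP$. A cartesian coherent sheaf on $V^\bullet(\eta,\lambda)$ has a connection, obtained by restricting its descent datum to the first infinitesimal neighbourhood of the diagonal. Hence it is locally free.

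With the notation of~\eqref{eq:Isoc}, restriction and~\eqref{eq:PhiV} give functors
\[
  \rho\colon\cH_{j+1}\to\cH_j,\qquad\Phi^*\colon\cH_j\to\cH_{j+1}.
\]
They commute with Frobenius pullback, and their composite in either order is Frobenius pullback. Let $\cH_j^\varphi$ be the category of objects of $\cH_j$ equipped with an isomorphism from their Frobenius pullback. On this category, Frobenius pullback is isomorphic to the identity. Thus $\rho\colon\cH_{j+1}^\varphi\to\cH_j^\varphi$ is an equivalence, and
\[
  \FIsoc(X,\Xb)=\varprojlim_j\cH_j^\varphi\simeq\cH_0^\varphi.
\]
The right-hand side is the heart of $\cP$.

Put $M'':=M^\vee\otimes M'$. Vector bundles on affinoids have no higher cohomology, so $R\Hom_{\cP}(M,M')=C_0^\bullet(M'')^{\varphi=1}$. As above, restriction and Frobenius give maps between $C_{j+1}^\bullet(M'')$ and $C_j^\bullet(M'')$ which commute with $\varphi$ and whose composites are $\varphi$. On the fibre of $\varphi-1$, the map $\varphi$ is homotopic to the identity. The transition maps of the tower $C_j^\bullet(M'')^{\varphi=1}$ are thus quasi-isomorphisms, and Lemma~\ref{lem:CA} completes the proof.
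\end{proof}

\subsection{Gluing}

We return to an arbitrary pair $(\Xb,D)$.

\begin{thm}\label{thm:global}
The category $\Perf(\FF_{X^\dagger})$ has a bounded $t$-structure, and there is a canonical equivalence $M\mapsto\cE(M)$ from $\FIsoc(X,\Xb)$ onto its heart. Each $\cE(M)$ is represented by a vector bundle on some $\FF_{X_N^\dagger}$, and
\[
  R\Hom\bigl(\cE(M),\cE(M')\bigr)\cong R\Gamma_{\rig}\bigl((X,\Xb),M^\vee\otimes M'\bigr)^{\varphi=1}.
\]
\end{thm}

\begin{proof}
Choose a finite open cover $\{\Xb_\alpha\}$ of $\Xb$ with a chart on each member. For a non-empty set $J$ of indices, let $\Xb_J$ be the corresponding intersection. As $\Xb$ is separated, $\Xb_J$ is closed in the product of the affine spaces indexed by $J$. This gives a chart on $\Xb_J$, with equations $f_J$, $g_{J,j}$ and associated category $\cP_J$.

Let $J\subset J'$. Modulo $p$ and the $g_{J',j}$, the polynomials $g_{J,j}$ vanish and $f_J$ is a unit multiple of $f_{J'}$. Since $|p|<\eta<\lambda$ and $|p|<\mu^N$, the coordinate projection maps each of the spaces $V^\bullet(\eta,\lambda)$, $U^\bullet(N,\mu)$ and $Q_N^\bullet$ for $J'$ into the corresponding space for $J$. It commutes with $\pi$ and with Frobenius, and it is flat on $V^\bullet(\eta,\lambda)$. The numerical conditions of Lemma~\ref{lem:cofinal} do not depend on the chart. Hence Theorem~\ref{thm:local} and Proposition~\ref{prop:heart} are functorial in $J$, and the functors $\cP_J\to\cP_{J'}$ are $t$-exact.

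The subpresheaves $X_{\alpha,N}^\dagger$ cover $X_N^\dagger$, and their intersections are the $X_{J,N}^\dagger$. Filtered colimits commute with finite limits, so
\[
  \Perf(\FF_{X^\dagger})\simeq\varprojlim_J\Perf(\FF_{X_J^\dagger})\simeq\varprojlim_J\cP_J.
\]
The last category has a bounded $t$-structure. By Proposition~\ref{prop:heart} and Zariski descent on $\Xb$, its heart is $\FIsoc(X,\Xb)$ and its mapping complexes are as stated. Since the cover is finite, one $N$ works in Theorem~\ref{thm:local} for all of its members.

Finally, two covers with charts are both contained in their union. The same functoriality then identifies the resulting functors $\cE$.
\end{proof}

\subsection{Fibres and the essential image}

\begin{defn}
The \emph{Riemann--Hilbert functor} is $\RH(M):=R\tau_*\cE(M)$.
\end{defn}

Let $A$ be a perfect $k$-algebra and let $x\in X(A)$. Evaluating $M$ on $W(A)$ gives a finite projective $W(A)[1/p]$-module $M_x$ with Frobenius. If $S\in\Pfd_k$ comes with a $k$-algebra map $A\to\cO^+(S)$, then $x$ defines a point $x_S\in X_N^\dagger(S)$ with $\cI=\cO^+$, for every $N$.

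\begin{lem}\label{lem:fibre}
The pullback of $\cE(M)$ along $x_S$ is the vector bundle on $\FF_S$ defined by the Frobenius module $M_x\otimes_{W(A)[1/p]}\cO_{Y_S}$.
\end{lem}

\begin{proof}
Locally, $x$ lands in a chart and $S$ has a pseudo-uniformiser $t$. Then $(x,t)$ lifts $x_S$ to $Q_N^0$. The composite $Y_S\to Y_{Q_N^0}\to\sP$ is given by the Teichm\"uller lifts $[x]\in W(A)^n$. We have $g_j([x])\in pW(A)$ and $f([x])\in W(A)^\times$, so it lands in every $V^0(\eta,\lambda)$. By construction, $\cE(M)$ pulls back to $[x]^*M=M_x\otimes\cO_{Y_S}$, compatibly with Frobenius. The identification does not depend on $t$, because the Taylor isomorphism is the identity on the diagonal. It is also compatible with the projections between charts, so it glues.
\end{proof}

\begin{cor}\label{cor:main}
The category $\BC(X^\dagger)$ is the heart of a bounded $t$-structure on $D_{\BC}(X^\dagger,\bQ_p)$. The functor $\RH$ is an equivalence $\FIsoc(X,\Xb)\simeq\BC(X^\dagger)$, and
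\[
  R\Hom\bigl(\RH(M),\RH(M')\bigr)\cong R\Gamma_{\rig}\bigl((X,\Xb),M^\vee\otimes M'\bigr)^{\varphi=1}.
\]
\end{cor}

\begin{proof}
Transport Theorem~\ref{thm:global} along Proposition~\ref{prop:BC}. It remains to show that the heart is $\BC(X^\dagger)$. Since $\cE(M)$ is a vector bundle, $\RH(M)$ lies in $\BC(X^\dagger)$.

Conversely, suppose that $\cG\in\Perf(\FF_{X^\dagger})$ satisfies $R\tau_*\cG\in\BC(X^\dagger)$. Let $\cE(M^i)$ be its cohomology objects. Let $x\in X(\kappa)$ with $\kappa$ an algebraically closed field, and let $S$ be a geometric point over $\kappa$. By Theorem~\ref{thm:ALB}(iii), $x_S^*\cG$ is a vector bundle in degree zero. On the other hand, the truncation triangles and Lemma~\ref{lem:fibre} show that its $i$-th cohomology sheaf is the vector bundle attached to $M^i_x$. Thus all fibres of $M^i$ vanish for $i\neq0$. An overconvergent isocrystal with vanishing fibres is zero, so $\cG$ lies in the heart.
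\end{proof}

\section{Application: slopes and rigid cohomology}

The \emph{slopes} of $M\in\FIsoc(X,\Xb)$ are the slopes of the isocrystals $M_x$, where $x$ runs through the points of $X$ with values in algebraically closed fields. They also control $\cE(M)$ near the boundary.

\begin{lem}\label{lem:slopes}
Suppose that the slopes of $M$ lie in a closed interval $I$, possibly unbounded. For large $N$, the slopes of $\cE(M)$ at all geometric points of $X_N^\dagger$ lie in $-I$.
\end{lem}

\begin{proof}
We may work in a chart. Represent $\cE(M)$ by a vector bundle at level $N$. By Theorem~\ref{thm:KL}(ii), the locus $\Omega\subset Q_N^0$ where its slopes lie in $-I$ is open.

Consider a geometric point $\Spa(C,\cO_C)\to Q_N^0$ with $|f|=1$. Its image in $X_N^\dagger$ is a point $x\in X(\kappa)$, where $\kappa$ is the residue field of $C$. Choose a $k$-algebra section $\kappa\to\cO_C$. Then this image is the point $x_S$ of Lemma~\ref{lem:fibre}, so the given point lies in $\Omega$.

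For integers $a>N$, consider the decreasing sequence of rational subsets
\[
  Q(a):=\bigl\{|g_j|\leq|t|\text{ for all }j,\ \ |t|\leq|f|^a\bigr\}\subset B.
\]
They lie in $Q_N^0$, because $|t|\leq|t|^{1-N/a}|f|^N$ on $Q(a)$. If a point belongs to every $Q(a)$, its rank one generisation satisfies $|f|=1$. Hence $\bigcap_aQ(a)\subset\Omega$. The sets $Q(a)\setminus\Omega$ are compact in the constructible topology, so one of them is empty. Fix such an $a$.

A geometric point of $X_a^\dagger$ lifts to some $x\in\cO_C^n$ with $f(x)\neq0$ and $|g_j(x)|<|f(x)|^a$. Choose $t\in C^\times$ with $|g_j(x)|\leq|t|<|f(x)|^a$ for all $j$. Then $(x,t)$ lies in $Q(a)\subset\Omega$, and it has the same image in $X_N^\dagger$ as the given point. The assertion thus holds at all levels $\geq a$.
\end{proof}

We say that an object of $D_{\BC}(X^\dagger,\bQ_p)$ has a property if its representative on $X_N^\dagger$ has that property for large $N$.

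\begin{thm}\label{thm:slopes}
Let $M\in\FIsoc(X,\Xb)$.
\begin{itemize}
\item[(i)] $\RH(M)$ lies in degree $0$ if and only if all slopes of $M$ are $\leq0$.
\item[(ii)] $\RH(M)$ lies in degree $1$ if and only if all slopes of $M$ are $>0$.
\item[(iii)] $\RH(M)$ is a $\bQ_p$-local system if and only if $M$ is unit-root.
\end{itemize}
In particular, the unit-root objects of $\FIsoc(X,\Xb)$ form a category equivalent to $\varinjlim_N\Loc_{\bQ_p}(X_N^\dagger)$, where $\Loc_{\bQ_p}$ denotes local systems of finite rank.
\end{thm}

\begin{proof}
The slopes of $M$ have bounded denominators, so positive slopes are bounded away from zero. The three ``if'' statements therefore follow from Lemma~\ref{lem:slopes} and Theorem~\ref{thm:KL}(iii).

If $-s$ is a slope of $M$, Lemma~\ref{lem:fibre} shows that $\BC(s)$ is a direct summand of a geometric fibre of $\RH(M)$ at every large level. By Theorem~\ref{thm:ALB}(iii), $\BC(s)$ is non-zero, and it is a summand of some $\bQ_p^{\oplus r}$ only for $s=0$. Together with Theorem~\ref{thm:KL}(iii), this proves the converses. Every $\bQ_p$-local system is a Banach--Colmez bundle, so the last assertion follows from Corollary~\ref{cor:main}.
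\end{proof}

\begin{remark}\label{rmk:Crew}
Let $X$ be smooth and let $M$ be unit-root. The local system $\mathbb L$ of Katz and Crew is the sheaf of Frobenius invariants of $M$ evaluated on Witt vectors. Thus $M_x=\mathbb L\otimes_{\bQ_p}W(A)[1/p]$, pro-\'etale locally on a perfect $X$-scheme $\Spec A$. By Lemma~\ref{lem:fibre} and~\eqref{eq:generators}, the pullback of $\RH(M)$ along any $x_S$ is the pullback of $\mathbb L$.
\end{remark}

\begin{cor}\label{cor:cohomology}
For integers $a\geq0$ and $b\geq1$,
\[
  R\Gamma_{\rig}(X,\Xb)^{\varphi^b=p^a}\cong\varinjlim_NR\Gamma\bigl(X_N^\dagger,\bB^{\varphi^b=p^a}\bigr),
\]
where the left-hand side is the fibre of $\varphi^b-p^a$. If $k$ is algebraically closed and $\Xb$ is proper, then for every $i$,
\[
  H^i_{\rig}(X)^{\varphi^b=p^a}\cong H^i\bigl(X^\dagger,\bB^{\varphi^b=p^a}\bigr).
\]
\end{cor}

\begin{proof}
Let $M$ be the constant $F$-isocrystal with basis $e_1,\dots,e_b$, where $\varphi(e_i)=e_{i+1}$ for $i<b$ and $\varphi(e_b)=p^{-a}e_1$. For any complex $E$ with a $\sigma$-semilinear endomorphism $\varphi$, eliminating $b-1$ coordinates gives $(E\otimes_KM)^{\varphi=1}\cong E^{\varphi^b=p^a}$.

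By construction, $\cE$ sends a constant $F$-isocrystal to the corresponding constant vector bundle. The bundle $\cE(M)$ has slope $a/b\geq0$, so $\RH(M)$ is the sheaf $\bB^{\varphi^b=p^a}$. Likewise, $\RH$ sends the unit object to $\bQ_p$. Corollary~\ref{cor:main}, applied to the unit object and $M$, gives the first isomorphism.

If $\Xb$ is proper, each $H^i_{\rig}(X)$ is finite-dimensional~\cite{Ked}. If moreover $k$ is algebraically closed, the Dieudonn\'e--Manin classification shows that $\varphi^b-p^a$ is surjective on it. The second isomorphism follows from the long exact sequence of the fibre.
\end{proof}

\end{document}
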